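# Entropy-Producing Solutions of the Compressible Euler Equations up to the Onsager Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drivas and Eyink showed that bounded weak solutions of the full compressible Euler system conserve entropy if they have more than $1/3$ of a derivative in $L^r$, $r\ge3$. They left open whether this is sharp for $r>3$, and on the torus for any $r$. We show that it is sharp for all $3\le r\le\infty$, even among solutions that obey the second law locally. For $d\ge3$ and every $\gamma<1/3$ we construct periodic $C^\gamma$ solutions with prescribed, strictly positive entropy production. The construction applies to every ideal gas, and to every analytic equation of state near a generic stable state. For $d\ge4$ it applies to an arbitrary equation of state. In those dimensions it also gives $C^\gamma$ incompressible Euler flows that satisfy the local energy inequality strictly.

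## 1. Introduction

Onsager [1] predicted that an ideal incompressible flow can dissipate energy only if its Hölder exponent is at most $1/3$. Conservation above this exponent was proved in [2, 3]. Isett [4] obtained non-conservative flows below it, building on the convex integration method of De Lellis and Székelyhidi [5]; see also [6, 7]. Strong limits of suitable viscous flows have a further property, emphasized by Duchon and Robert [8]: their dissipation is non-negative *locally*. The assertion that flows with this property reach the exponent $1/3$ is known as the strong Onsager conjecture.

We study the corresponding question for the full compressible Euler system
$$\partial_t\varrho+\nabla\cdot(\varrho v)=0,\qquad \partial_t(\varrho v)+\nabla\cdot(\varrho v\otimes v+pI)=0,\qquad \partial_tE+\nabla\cdot((E+p)v)=0.\tag{1}$$
Here $E=\frac12\varrho|v|^2+u$ and $p=p(u,\varrho)$. We write $s$ for the entropy per unit mass. The second law requires that the entropy production
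$$\Sigma:=\partial_t(\varrho s)+\nabla\cdot(\varrho sv)\tag{2}$$
be non-negative.

The singularity theorem of Drivas and Eyink [9, Theorem 3] concerns bounded weak solutions away from vacuum and phase transitions. It states that $\Sigma=0$ if, for some $r\ge3$, the $L^r$-based Besov exponents of $u,\varrho,v$ satisfy
$$2\min\{\sigma^u,\sigma^\varrho\}+\sigma^v>1,\qquad \min\{\sigma^u,\sigma^\varrho\}+2\sigma^v>1,\qquad 3\sigma^v>1.\tag{3}$$
The barotropic case is treated in [10]. Planar shocks show that (3) is sharp for $r=3$ on $\mathbb R^d$. A shock has only $1/r$ of a derivative in $L^r$, however, and sharpness for $r>3$ is posed as an open problem in [9].

The closest constructions are the following.

* Incompressible flows satisfying the local energy inequality were obtained in $C^{1/15-}$ by Isett [11] and in $C^{1/7-}$ by De Lellis and Kwon [12]. Giri and Kwon [13] reached $C^{1/7-}$ for entropy solutions of the isentropic system.
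* Giri, Kwon and Novack [14] proved the $L^3$-based strong Onsager conjecture for incompressible flow. Their solutions lie in $C_t(B^\beta_{3,\infty}\cap L^{1/(1-3\beta)})$, $\beta<1/3$, which gives neither continuity nor boundedness.
* Mao and Qu [15] constructed isentropic solutions with $C^{1/3-}$ momentum, without imposing the entropy inequality.

We obtain the Hölder exponent $1/3-$ and the local second law together. Throughout, "Gevrey" means of Gevrey class 2. Let $h(s,p)$ be the enthalpy per unit mass, so that $T=h_s$ and $1/\varrho=h_p$.

**Assumption 1.** On the open set of states considered, $h$ is Gevrey, $h_s,h_p,h_{ss}>0$ and $h_{pp}<0$. The function $\partial_s(h_{pss}/h_{ss})$ vanishes either identically or nowhere.

**Remark 1.** The inequalities express positivity of the temperature, the density, the heat capacity and the squared sound speed. For an ideal gas, $h_{pss}/h_{ss}$ is a constant multiple of $1/p$, so Assumption 1 holds on the whole state space. For any analytic equation of state, such as that of a van der Waals fluid in one phase, it holds near every strictly stable state outside a closed nowhere dense set.

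**Theorem 1.** *Let $d\ge3$, $0<\gamma<1/3$ and $t_*,\varrho_*>0$. Let $\bar s(t)$ be Gevrey near $[0,t_*]$, and suppose that Assumption 1 holds near the states with density $\varrho_*$ and entropy $\bar s(t)$. Then (1) has a weak solution*
$$u,\varrho,v\in C^\gamma(\mathbb T^d\times[0,t_*])\qquad\text{with}\qquad \Sigma=\varrho_*\,\frac{d\bar s}{dt}.$$
*Its pressure depends only on time, and $(\varrho,s)$ can be taken as close to $(\varrho_*,\bar s)$ as desired in the uniform norm. If $d\bar s/dt>0$, the solution can be chosen with smaller total kinetic energy at time $t_*$ than at time $0$.*

With one more dimension, the thermodynamic fields can be smooth.

**Theorem 2.** *Let $d\ge4$ and $0<\gamma<1/3$, and let $\varepsilon(t)$ be Gevrey near $[0,t_*]$. There is $v\in C^\gamma(\mathbb T^d\times[0,t_*])$ such that, in the sense of distributions,*
$$\nabla\cdot v=0,\qquad \partial_tv+\nabla\cdot(v\otimes v)=0,\qquad \partial_t\tfrac12|v|^2+\nabla\cdot\big(\tfrac12|v|^2v\big)=-\varepsilon.\tag{4}$$
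*Together with $\varrho=\varrho_*$ and $u=u_0+\varrho_*\int_0^t\varepsilon$, it solves (1) for every equation of state whose entropy is $C^1$ near these states, and $\Sigma=\varrho_*\varepsilon/T$.*

Since $C^\gamma\subset B^{\gamma}_{r,\infty}$ locally for every $r$, these theorems combine with [9] to give the exact threshold.

**Corollary.** *Under Assumption 1, for $d\ge3$ and each $3\le r\le\infty$, the critical Besov exponent for entropy conservation among solutions with $\Sigma\ge0$ is $1/3$. This holds on $\mathbb T^d$ and, in the local spaces of [9], on $\mathbb R^d$. For $d\ge4$, the threshold $1/3$ for $\sigma^v$ cannot be lowered even if $u$ and $\varrho$ are smooth.*

**Remark 2.** Theorem 2 with $\varepsilon>0$ proves the Hölder form of the strong Onsager conjecture for $d\ge4$. We do not prove it for incompressible flow in $d=3$. We also leave open the dimensions $d\le2$, the endpoint $\gamma=1/3$, and the sharpness of the first inequality in (3) when $\sigma^v>1/3$. Our solutions are not claimed to be inviscid limits.

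**Remark 3.** Several ingredients of the proof come from earlier work. These are the pipe flows of Daneri and Székelyhidi [16], transported phases and iterated antidivergences [17], subsolutions with an unresolved energy current [11, 12], and a constant reserve of stress [13]. Reshaping the stress before cancelling it is the strategy of [4, 7], although our method for doing so is different. The finite fixed-point iteration in Lemma 4 is in the spirit of Källén [18].

There are two new ingredients. First, the pipes are joined by a thin layer of entropy fluctuation. Divergence-free stresses and heat fluxes can then carry energy between pipes, and the leading error in the local energy balance cancels pointwise (Lemma 3). Second, the oscillations are never all switched off, which would leave their energy nowhere to go. We renew one phase at a time, across a thin wall in space-time where the velocity stress has rank one (Lemma 4).

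Section 2 defines subsolutions. Section 3 shows how to turn approximate two-scale subsolutions into exact ones. Section 4 constructs the pipe network, and Section 5 carries out one stage of the iteration. Theorems 1 and 2 are proved in Sections 6 and 7.

## 2. Subsolutions and Their Balance Equations

Both theorems follow from a construction on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ for the system
$$\mathcal D\varrho=0,\quad \mathcal D(\varrho v)=0,\quad \mathcal D(\varrho s)=\Sigma(t),\quad \mathcal D\big(\varrho[\tfrac12|v|^2+h(s,t)]\big)=\Pi(t),\quad \varrho=1/V(s,t),\tag{5}$$
where $\mathcal Df=\partial_tf+\nabla\cdot(fv)$. The data $h,V,\Sigma,\Pi$ are Gevrey near a Gevrey curve $s=\bar s(t)$, with $V>0$ and $h_{ss}>0$. Set
$$T=h_s,\qquad\kappa=\sqrt{h_{ss}},\qquad\vartheta=\int_{\bar s(t)}^s\kappa\,ds,\qquad\Gamma=V_{ss}/h_{ss}.$$
We assume that $\Gamma_\vartheta$ vanishes identically or nowhere. The unknown is $U=(v,\vartheta)\in\mathbb R^4$. We put $\partial_4=0$ and regard $\mathbb R^3$ as a subspace of $\mathbb R^4$.

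*Subsolutions:* Consider smooth fields $(U,R,\varphi,\varsigma)$, where $R$ is a symmetric $4\times4$ matrix, $\varphi\in\mathbb R^3$ and $\varsigma\in\mathbb R$. Write $\mathsf R$ for the upper $3\times3$ block of $R$, and $q=(R_{i4})_{i\le3}$. Define
$$1/\varrho=V+\tfrac12\Gamma R_{44}+\tfrac16\Gamma_\vartheta\,\varsigma,\qquad e=\tfrac12|v|^2+\tfrac12\operatorname{tr}R+h.\tag{6}$$
The fields form a *subsolution* if the following residuals vanish:
$$\begin{aligned}
\mathcal R_0&=\mathcal D\varrho,&\mathcal R_s&=\mathcal D(\varrho s)+\nabla\cdot(\varrho q/\kappa)-\Sigma,\\
\mathcal R_v&=\mathcal D(\varrho v)+\nabla\cdot(\varrho\mathsf R),\qquad&\mathcal R_e&=\mathcal D(\varrho e)+\nabla\cdot\big(\varrho[\mathsf Rv+Tq/\kappa+\varphi]\big)-\Pi.
\end{aligned}\tag{7}$$
Let $R_*=\operatorname{diag}(1,1,1,4)$, and let $\pi$ be a constant. We call $(U,R,\varphi,\varsigma)$ a *subsolution with offset* $\pi$ if $(U,R+\pi R_*,\varphi,\varsigma)$ is a subsolution.

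*Reduced Balances:* Let $D_t=\partial_t+v\cdot\nabla$. The *reduced residuals* are
$$\nabla\cdot v,\qquad\mathcal M=D_tU+\nabla\cdot R,\qquad\mathcal E=\tfrac12D_t\operatorname{tr}R+R:\nabla U+\nabla\cdot\varphi.\tag{8}$$
Put $\hat{\mathcal R}_f=(\mathcal R_f-f\mathcal R_0)/\varrho$ for $f=v,s,e$. The chain rule and the identity $\nabla T=\kappa\nabla\vartheta$ give
$$\begin{aligned}
\mathcal R_0/\varrho&=\nabla\cdot v+D_t\log\varrho,\\
\hat{\mathcal R}_v&=(\mathcal M_i)_{i\le3}+\mathsf R\nabla\log\varrho,\\
\kappa\hat{\mathcal R}_s&=\mathcal M_4+q\cdot\nabla\log(\varrho/\kappa)-\vartheta_t-\kappa\Sigma/\varrho,\\
\hat{\mathcal R}_e-v\cdot\hat{\mathcal R}_v-T\hat{\mathcal R}_s&=\mathcal E+\varphi\cdot\nabla\log\varrho+h_t+(T\Sigma-\Pi)/\varrho.
\end{aligned}\tag{9}$$
Here $\vartheta_t$ and $h_t$ are taken at fixed $s$.

*Units:* Working *in units $(\delta,\tau)$* means measuring time in units of $\tau$ and length in units of $\delta\tau$. The quantities $v,s,\vartheta$ are measured in units of $\delta$, the quantities $h,R,\pi$ in units of $\delta^2$, and $\varphi,\varsigma$ in units of $\delta^3$. The density is not rescaled.

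Equations (5)–(9) keep their form. The coefficients $V,\kappa,\delta T,\delta^{-2}\Gamma,\delta^{-3}\Gamma_\vartheta$ become fixed functions of $(\delta\vartheta,\tau t)$. The terms $\vartheta_t,\Sigma$ acquire a factor $\tau/\delta$, and $h_t,T\Sigma,\Pi$ acquire a factor $\tau/\delta^2$.

We assume throughout that, in the original units, $U$ lies in a fixed compact subset of the domain of the data. This is verified in Section 6.

## 3. Two-Scale Estimates

Let $f$ depend on $(t,x)$ and possibly on a periodic variable $y$. We write $f=\mathcal O(A)$ if at every space-time point $X$
$$\big|(\partial_t+v(X)\cdot\nabla)^j\partial_x^\alpha\partial_y^\beta f(X,y)\big|\le A\,C^{1+l}(l!)^2,\qquad l=j+|\alpha|+|\beta|\ge0.\tag{10}$$
The coefficient $v(X)$ is frozen when differentiating. We write $\|f\|\le A$ if (10) holds with $C=1$.

Constants may depend on bounds for the data, on an integer $m$ fixed in Section 5, and on fixed cutoffs and profiles. They never depend on the stage of the iteration.

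We use the standard closure properties of Gevrey classes, proved by majorants; see [19] for the last two. Differentiation, products, composition, non-degenerate implicit functions and flows of vector fields preserve uniform Gevrey bounds, up to a change of constant.

**Lemma 1.** *Suppose $\nabla v,D_tv=\mathcal O(1)$. Then (10) is equivalent to ordinary Gevrey bounds on boxes of fixed size centered at each $X$, in the frame moving with velocity $v(X)$. Changing $v$ by a bounded field changes only the constant in (10). The operations just listed, the derivative $D_t$, and the solution of linear transport equations along $v$ for bounded times all preserve $\mathcal O$-bounds.*

*Proof.* A bounded change of the frozen velocity is a bounded linear substitution of the derivatives. In the moving frame we have $v(X)=0$, $|\nabla v|\le C$ and $|\partial_tv|\le C(1+|v|)$. Hence $v$ is bounded on the box, which gives the equivalence. In particular, $\nabla v$ and $D_tv$ have ordinary Gevrey bounds there. So does $v$, since it solves the linear ordinary differential equation $\partial_tv=D_tv-(v\cdot\nabla)v$ with these coefficients. The remaining assertions follow from the closure properties in this frame. ∎

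*Two-Scale Fields:* Let the side of the torus be an integer, and let $N$ be a large integer. Consider phases $Y=(Y_1,Y_2,Y_3)$ with $Y-x$ periodic. Let $\Lambda$ be the matrix with rows $\nabla Y_l$. We assume that $\Lambda$ is close to $I$ and that $\Lambda,D_tY=\mathcal O(1)$.

A two-scale field $f(t,x,y)$, $y\in\mathbb T^3$, represents the function $f(t,x,NY)$. Its mean in $y$ is $\langle f\rangle$, and $f^\circ=f-\langle f\rangle$. Derivatives of the represented function correspond to the commuting operators
$$\partial_t^*=\partial_t+N\partial_tY\cdot\nabla_y,\qquad\nabla^*=\nabla+N\nabla^\Lambda,\qquad\nabla^\Lambda:=\Lambda^{\top}\nabla_y.$$
Residuals of two-scale fields are always computed with these operators. Note that $\langle\partial^*f\rangle=\partial\langle f\rangle$.

We allow a phase $Y_i$ to jump across a hypersurface, provided that all two-scale fields are independent of $y_i$ in a neighborhood of it. Inside that neighborhood, the $i$th row of $\Lambda$ is interpolated smoothly. The operations of this section preserve independence of $y_i$ on open sets.

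Write $\Delta^*=\nabla^*\cdot\nabla^*=N^2\Delta^\Lambda+\mathcal H$, where $\Delta^\Lambda=\nabla^\Lambda\cdot\nabla^\Lambda$. The operator $\mathcal H$ maps $\mathcal O(A)$ to $\mathcal O(NA)$. On fields of mean zero, $\mathcal G_0=(N^2\Delta^\Lambda)^{-1}$ maps $\mathcal O(A)$ to $\mathcal O(A/N^2)$, by Fourier series. Hence
$$\mathcal G=\sum_{j<J}(-\mathcal G_0\mathcal H)^j\mathcal G_0$$
is a left and right inverse of $\Delta^*$ on such fields, with relative error $\mathcal O(N^{-J})$. We call a term *negligible* if it is $\mathcal O(N^{C-J})$, with the exponent $C$ independent of $J$. The integer $J$ is taken large and then fixed.

For mean-zero scalars $f$ and vectors $F$, define
$$\mathcal Af=\nabla^*\mathcal Gf,\qquad(\mathcal AF)_{ij}=\partial_i^*\mathcal GF_j+\partial_j^*\mathcal GF_i-\partial_i^*\partial_j^*\mathcal G\,\nabla^*\!\cdot\mathcal GF.\tag{11}$$
The operator $\mathcal A$ gains a factor $N^{-1}$ and produces fields of mean zero. It is a right inverse of $\nabla^*\cdot$ up to negligible terms.

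The next result lets us work with the reduced residuals alone. In a flux, $R'W$ denotes the first three components of that vector.

**Proposition 1.** *Let $\epsilon\le1/N$, $N^{-C}\le\delta\le\epsilon$ and $\tau\le\epsilon\delta^2$. In units $(\delta,\tau)$, let $(U,R,\varphi,\varsigma)$ be a subsolution with offset in $[0,1]$ and with $\nabla U,D_tU,R,\varphi,\varsigma=\mathcal O(1)$. Then its reduced residuals are $\mathcal O(\epsilon)$.*

*Let $W=(w,\theta),R',\varphi',\varsigma'=\mathcal O(1)$ be two-scale fields, and put $U'=U+W$. Suppose that the reduced residuals of $(U',R',\varphi')$ are $\mathcal O(N\epsilon)$. Suppose also that, up to $\mathcal O(\epsilon)$,*
$$\begin{gathered}
\langle W\rangle=0,\qquad\langle W\otimes W+R'\rangle=R,\qquad\langle\theta^3+3\theta R'_{44}+\varsigma'\rangle=\varsigma,\\
\big\langle\tfrac12(|W|^2+\operatorname{tr}R')w+R'W+\varphi'\big\rangle=\varphi.
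\end{gathered}\tag{12}$$
*Then the primed fields can be changed by $\mathcal O(\epsilon)$ so that they represent a subsolution with the same offset. No change is made on an open time interval where the primed and unprimed fields agree.*

*Proof.* In each line of (9), the terms after the first on the right are $\mathcal O(\epsilon)$ for the unprimed fields and $\mathcal O(N\epsilon)$ for the primed ones. The offset changes the reduced residuals only by adding $\pi\nabla\cdot v$ to $\mathcal E$. This proves the first assertion.

The hypotheses persist when $\pi R_*$ is added to $R$ and $R'$, so we may take the offset to be zero. They also persist under changes of size $\mathcal O(\epsilon)$.

*Densities:* Let $h^*=h+\frac12R_{44}$ and $\mu=\varrho'/\varrho=1+\mathcal O(\delta)$. We first arrange that $\varrho',\varrho's',\varrho'h^{*\prime}$ have means $\varrho,\varrho s,\varrho h^*$. This is equivalent to $\langle\mu B_l\rangle=0$ for
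$$B_1=\kappa(s'-s),\qquad B_2=2[h^{*\prime}-h^*-T(s'-s)],\qquad B_3=\frac1{\varrho'}-\frac1\varrho-V_s(s'-s)-\tfrac12\Gamma B_2.$$
Taylor's formula gives $B_1=\theta+\mathcal O(\delta)$ and $B_2=\theta^2+R'_{44}-R_{44}+\mathcal O(\delta)$. By (6),
$$B_3=\int_s^{s'}(s'-\sigma)\,[\Gamma(\sigma)-\Gamma(s)]\,h_{ss}(\sigma)\,d\sigma+\tfrac12(\Gamma'-\Gamma)R'_{44}+\tfrac16(\Gamma'_\vartheta\varsigma'-\Gamma_\vartheta\varsigma).$$
If $\Gamma_\vartheta\equiv0$, then $B_3\equiv0$. Otherwise
$$6B_3/\Gamma_\vartheta=\theta^3+3\theta R'_{44}+\varsigma'-\varsigma+\mathcal O(\delta).$$

Add $y$-independent unknowns to $\theta$ and $R'_{44}$, and in the second case also to $\varsigma'$. By (12), the equations hold up to $\mathcal O(\epsilon)$ when these unknowns vanish. Their Jacobian is triangular with unit diagonal, up to $\mathcal O(\delta)$. The implicit function theorem gives a solution of size $\mathcal O(\epsilon)$.

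*Fluxes:* We treat mass, momentum, entropy and energy in this order, changing $w,\mathsf R',q',\varphi'$ respectively. None of these changes affects $\varrho'$ or an earlier balance. At each step, the density in the balance under consideration already has the correct mean. Its flux has the correct mean precisely when, respectively,
$$\begin{gathered}
\langle\mu w\rangle=0,\qquad\langle\mu(w\otimes w+\mathsf R')\rangle=\mathsf R,\qquad\langle\mu(B_1w+\kappa q'/\kappa')\rangle=q,\\
\Big\langle\mu\Big[\tfrac12(|w|^2+\operatorname{tr}\mathsf R'+B_2)w+\mathsf R'w+\frac{T'-T}{\kappa'}q'+\varphi'\Big]\Big\rangle=\varphi.
\end{gathered}$$
Since $(T'-T)/\kappa'=\theta+\mathcal O(\delta)$, each relation holds up to $\mathcal O(\epsilon)$ by (12). A $y$-independent change of that size makes it exact.

The corresponding residual in (7) then has mean zero. It is $\mathcal O(N\epsilon)$ by (9), because the earlier residuals are already negligible. Subtracting $\mathcal A$ of this residual from the flux is a change of size $\mathcal O(\epsilon)$. It preserves the mean and leaves a negligible residual.

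*Negligible Residuals:* Let $\mathbf C=(\varrho,\varrho s,\varrho h^*;\mathbf j,\mathcal T,\mathbf j_s,\mathbf j_e)$, where the last four entries are the fluxes in (7). The system (7) reads $\mathcal L\mathbf C=(0,0,\Sigma,\Pi)$, with
$$\mathcal L\mathbf C=\big(\partial_t\varrho+\nabla\cdot\mathbf j,\ \ \partial_t\mathbf j+\nabla\cdot\mathcal T,\ \ \partial_t(\varrho s)+\nabla\cdot\mathbf j_s,\ \ \partial_t(\varrho h^*+\tfrac12\operatorname{tr}\mathcal T)+\nabla\cdot\mathbf j_e\big).$$

There is a constant-coefficient differential operator $\mathcal Q$, with zero density components, such that $\mathcal L\mathcal Q=\Delta^4$. To find it, solve formally for the four fluxes in order, using (11) with $\Delta^{-1}$ in place of $\mathcal G$. At most four inverse Laplacians occur in any term. Then multiply by $\Delta^4$.

We have $\langle\mathbf C'\rangle=\mathbf C$. Using starred derivatives, set
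$$\mathbf C''=\mathbf C+(\Delta^4-\mathcal Q\mathcal L)\,\mathcal G^4(\mathbf C')^\circ.$$
Then $\mathcal L\mathbf C''=\mathcal L\mathbf C$ exactly.

The difference $\mathbf C''-\mathbf C'$ is negligible. Indeed, $\Delta^4\mathcal L\mathcal G^4(\mathbf C')^\circ$ is negligible. Hence so is $\mathcal L\mathcal G^4(\mathbf C')^\circ$, since $\mathcal G$ is an approximate left inverse. The factors $v,T=\mathcal O(1/\delta)$ and the derivative $\partial_t=D_t-v\cdot\nabla$ cost only fixed powers of $N$.

Finally, recover $U',R',\varphi'$ from $\mathbf C''$. If $\Gamma_\vartheta\ne0$, define $\varsigma'$ by (6). These operations again cost only fixed powers of $N$. If $\Gamma_\vartheta\equiv0$, then $V=c_0(t)+c_1(t)s+\Gamma(t)h$, and (6) is the relation
$$c_0\varrho+c_1\varrho s+\Gamma\varrho h^*=1.$$
This relation is preserved, because $\Delta^4\mathcal G^4$ commutes with functions of $t$.

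Every operation used is local in $(t,x)$, which proves the last assertion. ∎

## 4. The Pipe Network

*Geometry:* Let $\Xi$ consist of the nine vectors $e_i$ and $e_i\pm e_j$, $i<j$, in $\mathbb R^3$. Choose closed lines in $\mathbb T^3$ with these directions, and join them by arcs. In general position, the resulting connected graph is embedded and is disjoint from its image under $y\mapsto-y$.

Let $\mathcal S_0$ be the boundary of a thin neighborhood of the graph, smoothed to a connected Gevrey surface. We arrange that for each $\xi\in\Xi$ it contains a strip invariant under translation along $\xi$.

In a thin tube around a line of the strip for $e_i$, place two circular cylinders $\mathcal B_i,\mathcal S_i$ parallel to $e_i$. The *bridge* $\mathcal B_i$ crosses both $\mathcal S_0$ and $\mathcal S_i$ transversally. There are no other intersections among the seven surfaces, which we call *shells*.

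Each shell has a signed distance $\ell$ and a collar $\{|\ell|<\ell_0\}$. For small $\ell_0$, collars meet only near crossings, and their union $\mathcal C$ is disjoint from $-\mathcal C$. Near a crossing, the two distances and $y_i$ are coordinates on $(-\ell_0,\ell_0)^2\times\mathbb T$.

All profiles below are Gevrey functions supported in $\mathcal C$ and then extended evenly to $-\mathcal C$. Averages refer to the extended functions.

*Profiles:* We use the following observation. Among the profiles supported in a given open set, any subspace of finite codimension contains an $f$ with $\langle f^3\rangle\ne0$. Otherwise, polarization would show that all the functionals $\langle f^2\,\cdot\,\rangle$ annihilate the subspace. This is impossible, because infinitely many of its elements have disjoint supports. Thus a third moment can be cancelled by adding a profile with disjoint support, without disturbing finitely many linear conditions.

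On each of $\mathcal S_0,\dots,\mathcal S_3$, choose functions $g=G(\ell)$ and $\tilde g=\tilde G(\ell)$, compactly supported in the collar. We require $G'\ne0$ and $\tilde G=0$ near $\ell=0$, and
$$\langle g\rangle=\langle\tilde g\rangle=\langle g^3\rangle=0,\qquad\langle g^2\rangle=1,\qquad\langle g^2\tilde g\rangle\ne0.$$

A *pipe* is a field $f\xi$ with $\xi\cdot\nabla_yf=0$ and $\langle f\rangle=\langle f^3\rangle=0$. We choose the following pipes.

* On each bridge $\mathcal B_i$, take a pipe along $e_i$ with $f=f(\ell)$ and $\langle f^2\rangle=1$. It is orthogonal to $g,\tilde g,g^2,g\tilde g,\tilde g^2$ for both shells that it crosses.
* On $\mathcal S_0$, take a *stress pipe* for each $\xi\in\Xi$, with $\langle fg\rangle=\langle fg^2\rangle=0$ and $\langle f^2\rangle=1$.
* Along each $e_i$, on both $\mathcal S_0$ and $\mathcal S_i$, take a *heat pipe* with $(\langle fg\rangle,\langle fg^2\rangle)=(1,0)$ and a *flux pipe* with $(\langle fg\rangle,\langle fg^2\rangle)=(0,2)$.

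The stress, heat and flux pipes lie in disjoint thin tubes away from the collars of the bridges. On these tubes $G'\neq0$, $\tilde G=0$, and $\ell$ is invariant along the pipe. The linear conditions can be met because $1,g,g^2$ are linearly independent on each tube.

*Blocks:* Block $0$ consists of $\mathcal S_0$ and its stress, heat and flux pipes. For $i=1,2,3$, block $i$ consists of $\mathcal S_i$, its two pipes, and $\mathcal B_i$. Given amplitudes, a block defines
$$W^{(l)}=\Big(\Lambda^{-1}\sum_k\alpha_kf_k\xi_k,\ \ \beta g+\tilde\beta\tilde g\Big).$$
Any sum $W=(w,\theta)$ of the four blocks is even, and by construction
$$\langle W\rangle=0,\qquad\nabla^\Lambda\cdot w=0,\qquad w\cdot\nabla^\Lambda W=0.\tag{13}$$

Extend $\Lambda$ to $\mathbb R^4$ by $\Lambda e_4=e_4$, and define the moments
$$\mathbf m(W)=\big(\Lambda\langle W\otimes W\rangle\Lambda^\top,\ \Lambda\langle\tfrac12|W|^2w\rangle,\ \langle\theta^3\rangle\big).$$
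They are additive over the blocks, by disjointness of supports and the conditions on the bridges.

We call five entries of a triple $\mathbf m$ *$i$-longitudinal*: the matrix entries $ii$, $i4$, $44$, the vector entry $i$, and the scalar. The others are *transverse*.

**Lemma 2.** *Block $0$ realizes every $\mathbf m$ near $\mathbf m_0=(\operatorname{diag}(\frac12,\frac12,\frac12,1),0,0)$. Block $i$ realizes every $i$-longitudinal $\mathbf m$ whose entries $ii$ and $44$ lie in $[\frac14,7]$ and whose other entries are small. The amplitudes are analytic in $\mathbf m$. The amplitudes $\beta$ and those of the bridges are bounded below.*

*Proof.* At $\tilde\beta=0$, the map $(\beta,\tilde\beta)\mapsto(\langle\theta^2\rangle,\langle\theta^3\rangle)$ has value $(\beta^2,0)$ and Jacobian determinant $6\beta^3\langle g^2\tilde g\rangle$. This determines $\beta$ and $\tilde\beta$.

A heat pipe of amplitude $\alpha$ contributes $\alpha\beta$ to the entry $i4$. A flux pipe contributes $\alpha\beta^2$ to the vector entry $i$. This determines their amplitudes, which are small. Subtract their contributions from the $3\times3$ block of the matrix.

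In block $i$, the remainder is a positive multiple of $e_i\otimes e_i$, and the bridge supplies it. In block $0$, the remainder is near $\frac12I$. The matrices $\xi\otimes\xi$, $\xi\in\Xi$, span the symmetric matrices and sum to $5I$. So the remainder is a combination of them with positive coefficients depending linearly on it. Take square roots. ∎

The next lemma says that the work done by a stress on the network can be cancelled pointwise, apart from its average.

**Lemma 3.** *Fix $i\in\{1,2,3\}$, and let $W=W^{(i)}+\chi\sum_{l\ne i}W^{(l)}$. Suppose that $\chi$, $\Lambda$ and the moments of the blocks are $\mathcal O(1)$ functions of $(t,x)$, with the moments in the ranges of Lemma 2. Let $S^0=\mathcal O(1)$ be a symmetric $4\times4$ field, odd in $y$. Then there are $B=\mathcal O(1)$ and an odd, symmetric, trace-free $S=\mathcal O(1)$ with*
$$\nabla^\Lambda\cdot S=\nabla^\Lambda\cdot S^0,\qquad S:\nabla^\Lambda W=\langle S^0:\nabla^\Lambda W\rangle\,B.\tag{14}$$
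*If $\tilde\chi=\mathcal O(1)$ and $\tilde\chi\chi=\chi$, then $S$ can be taken independent of $y_i$ wherever $\tilde\chi=0$ and $S^0$ is independent of $y_i$.*

*Proof.* We work in $\mathcal C$, with $(t,x)$ as a parameter. Each shell carries a scalar $AF(\ell)$, which is $\theta$ on $\mathcal S_l$ and the amplitude times the profile on a bridge. Here $A=1$ in block $i$, and $A=\chi$ otherwise. The integral $\int F'^2\,d\ell$ is bounded below.

A *load* on a shell is a function $AF'(\ell)\,b$ with $b=\mathcal O(1)$. The work $S^0:\nabla^\Lambda W$ is a sum of loads. In particular, the work on a stress, heat or flux pipe is a load on its host shell, since $F'$ is bounded away from zero on the pipe. When $A=\chi$, we replace $b$ by $\tilde\chi b$.

Call two functions *equivalent* if they differ by $X:\nabla^\Lambda W$, where $X=\mathcal O(1)$ is symmetric, is supported in $\mathcal C$, and satisfies $\nabla^\Lambda\cdot X=0$.

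*Transport Along a Shell:* We claim that a load is equivalent to zero if $b$ has zero integral on each level surface of $\ell$.

Multiply $b$ by a cutoff in $\ell$ that equals one on the support of $F$. Then $\nabla_y\cdot(b\nabla_y\ell)$ also has zero integral on each level surface. These surfaces are connected, so it is the divergence of a tangential field. That field is obtained linearly and with Gevrey bounds. On $\mathcal S_0$ we use a partition of unity and one-dimensional integrations. On the cylinders we use Fourier series, which preserves invariance along the axis. Subtracting the tangential field gives $\mathbf J$, supported in the collar, with
$$\nabla_y\cdot\mathbf J=0,\qquad\mathbf J\cdot\nabla_y\ell=b.$$
On $\mathcal S_l$, the choice $X=e_4\otimes\Lambda^{-1}\mathbf J+\Lambda^{-1}\mathbf J\otimes e_4$ proves the claim.

Now consider a bridge, say along $e_1$, and put $\mathbf e=\Lambda^{-1}e_1$. For $c=2,3$, choose $\lambda_c$ so that $\mathbf n_c=\Lambda^{-1}(e_c+\lambda_ce_1)$ is orthogonal to $\mathbf e$. Then
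$$\mathbf e\cdot\nabla^\Lambda=\partial_{y_1},\qquad\mathbf n_c\cdot\nabla^\Lambda=\mathsf D_c:=\partial_{y_c}+\lambda_c\partial_{y_1}.$$
Write $\mathbf e\odot\mathbf n=\mathbf e\otimes\mathbf n+\mathbf n\otimes\mathbf e$. Split $b$ into its average in $y_1$ and a remainder $b_1$.

For the average, construct $\mathbf J(y_2,y_3)$ as above in the cross-section, and take
$$X=|\mathbf e|^{-2}\sum_c\mathbf J_c\ \mathbf e\odot\mathbf n_c.$$

For the remainder, solve $\partial_{y_1}\mathsf D_c\phi_c=-b_1\partial_{y_c}\ell$ in a tube containing the collar. This is done by integrating first in $y_1$ and then along the lines of $\mathsf D_c$. Multiply $\phi_c$ by the cutoff in $\ell$, and take the Airy stress
$$X=|\mathbf e|^{-2}\sum_c\Big(\partial_{y_1}^2\phi_c\ \mathbf n_c\otimes\mathbf n_c-\partial_{y_1}\mathsf D_c\phi_c\ \mathbf e\odot\mathbf n_c+\mathsf D_c^2\phi_c\ \mathbf e\otimes\mathbf e\Big).$$

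Both tensors are divergence-free and do work only on this bridge. Their works add up to $AF'(\ell)b$. The claim follows.

*Transfer Between Shells:* Let shells $j$ and $k$ cross, with $A_j=A_k$ or $A_k=1$. In the coordinates of one crossing, write the volume element as $\mathsf j\,d\ell_j\,d\ell_k\,dy_\parallel$. Put
$$\nu_j=F_j'^2\Big/\!\int F_j'^2,\qquad B_{jk}=\nu_j(\ell_j)\,\nu_k(\ell_k)/\mathsf j.$$
Let $L=A_jF_j'b$ be a load on shell $j$, and let $\bar b(\ell_j)$ be the integral of $b$ over the level surface. By the claim, $L$ is equivalent to
$$A_jF_j'(\ell_j)\,\bar b(\ell_j)\,\nu_k(\ell_k)/\mathsf j.$$
This function is also a load on shell $k$, because $\nu_k$ is divisible by $F_k'$ and $A_j$ is divisible by $A_k$. By the claim for shell $k$, it is equivalent to $(\int L\,dy)\,B_{jk}$. That is again a load on shell $k$.

*Conclusion:* Transfer and add the loads along $\mathcal S_l\to\mathcal B_l\to\mathcal S_0$ for $l\ne0,i$, and then along
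$$\mathcal S_0\to\mathcal B_i\to\mathcal S_i\to\mathcal B_i.$$
This gives $X$ such that $(S^0-X):\nabla^\Lambda W$ equals, on $\mathcal C$, the total work on $\mathcal C$ times an $\mathcal O(1)$ function. That total is $\frac12\langle S^0:\nabla^\Lambda W\rangle$.

Set $S=S^0-X(y)+X(-y)$. Then redefine $S_{44}$ so that $\operatorname{tr}S=0$; this entry does not appear in (14).

Where $\tilde\chi=0$, only $\mathcal B_i$ and $\mathcal S_i$ contribute to $X$. The operations on these two shells preserve independence of $y_i$. ∎

## 5. The Iteration

Fix an integer $m\ge4$, and put $K=8m(m+1)$. To a small $\delta$ associate
$$n=\lceil\delta^{-1/K}\rceil,\qquad a=n^{-m}.$$
A subsolution with offset is *at scale $(\delta,\tau)$* if $1/(\delta\tau)$ is an integer, $\tau\le\delta^{2+4/m}$, and in units $(\delta,\tau)$
$$\|\nabla U\|,\ \|D_tU\|\le1/n,\qquad\|R\|\le a^2/n,\qquad\|\varphi\|,\ \|\varsigma\|\le a^3/n.\tag{15}$$

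Set $\delta_+=a\delta$, with associated $n_+$ and $a_+$, and put
$$M=n_+^{2m+2},\qquad\tau_+=\tau/(Mn_+^2).$$
For small $\delta$ we have $n^{-K}\le\delta\le n^{-K/2}$ and $n\le n_+\le2n^{1+m/K}\le n^2$. Consequently
$$\delta\le M^{-4},\qquad\tau/\delta^2\le M^{-4},\qquad a^{-2}\le M,\qquad a^{2+5/m}\le\tau_+/\tau\le a^{2+4/m}.\tag{16}$$

**Proposition 2.** *Let $\delta$ be sufficiently small. Suppose a subsolution at scale $(\delta,\tau)$ has offset $\pi\in[\delta_+^2,2\delta_+^2]$ in the original units. Then there is a subsolution at scale $(\delta_+,\tau_+)$ with offset $\pi-\delta_+^2$ and $|U_+-U|\le C\delta_+$. Its time interval is shorter by at most $10\tau$ at each end.*

We begin in units $(\delta,\tau)$. For $j\in\mathbb Z$, *window $j$* is the interval $|t-j|\le\frac12$. Its *axis* is $e_i$ with $i\equiv j$. Spatial indices are read modulo $3$.

In window $j$, let $D_t\psi=0$ with $\psi=x_i$ at $t=j$. Put
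$$\eta=\psi/a\in\mathbb T,\qquad z=t-j-\tfrac18\sin2\pi\eta.$$
The hypersurface $z=0$ is the *wall*. It separates the beginning of the window from its end.

Choose a Gevrey function $0\le\chi_0(z)\le1$ that vanishes for $|z|\le3z_0$ and equals one for $|z|\ge4z_0$. Averaging in $\eta$, define
$$\chi=\chi_0/\langle\chi_0^2\rangle^{1/2}.$$
For a small fixed $z_0$, we have $\chi^2\le1.1$, and $\chi=1$ for $|t-j|\ge\frac15$.

Let $P_*$ be the diagonal matrix with entry $1$ in position $i$, entries $\chi^2$ in the other two spatial positions, and last entry $6-2\chi^2$. Then
$$\langle P_*\rangle=R_*,\qquad P_*e_i=e_i,\qquad\operatorname{tr}P_*=7.\tag{17}$$

**Lemma 4.** *Under the hypotheses of Proposition 2, there is a subsolution $(\tilde U,\tilde R,\tilde\varphi,\tilde\varsigma)$ with offset $\pi-\delta_+^2$, together with phases $Y^{(j)}$ defined for $|t-j-\frac12|\le2$. In units $(\delta_+,\tau)$ they satisfy:*

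1. *$\tilde U-U$, $\nabla\tilde U$, $\tilde D_t\tilde U$, $\tilde R-P_*$, $\tilde\varphi$ and $\tilde\varsigma$ are $\mathcal O(1/n)$.*
2. *$Y^{(j)}-x_{j+2}$ is periodic, $\nabla Y^{(j)}=e_{j+2}+\mathcal O(1/n)$, and $\tilde D_tY^{(j)}=\mathcal O(M^{-2})$.*
3. *On the part of window $j$ where $\chi<\frac12$, both $Y=Y^{(j-1)}$ and $Y=Y^{(j)}$ satisfy*
$$\tilde R\nabla Y=\chi^2\big(\nabla Y+\mathcal O(1/n)\big)+\mathcal O(M^{-2}),\qquad\tilde\varphi\cdot\nabla Y=\mathcal O(M^{-2}).$$

*Proof.* Work in units $(\delta,\tau)$, and regard $(U,R+a^2R_*,\varphi,\varsigma)$ as a subsolution with the lowered offset. Consider one window. After relabeling, it is centered at $t=0$ and has axis $e_1$. The indices $b,c$ range over $\{2,3\}$.

We use two-scale fields depending only on $\eta$, with $N=1/a$. Put
$$\bar\nabla=a\nabla^*=a\nabla+\nabla\psi\,\partial_\eta,\qquad\bar{\mathcal A}=\mathcal A/a.$$
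We have $\nabla\psi=e_1+\mathcal O(1/n)$ and $a\le1/n$. So, up to operators that gain a factor $1/n$, $\bar\nabla$ equals $e_1\partial_\eta$. To the same accuracy, $\bar{\mathcal A}$ applies $\partial_\eta^{-1}$ and places the result in the first component, or in the first row and column.

*A Family of Perturbations:* The controls are $\mathbf c=(\omega_2,\omega_3,H,\Psi)$. Here $H$ is symmetric with only the entries $H_{bc}$ and $H_{b4}$, and $\Psi=(0,\Psi_2,\Psi_3)$. All controls have mean zero and vanish for $|t|\ge\frac25$. Define successively
$$\begin{aligned}
Z^0&=-\textstyle\sum_be_b\,D_t\partial_\eta\omega_b,\qquad Z=Z^0-\bar{\mathcal A}\,\bar\nabla\cdot Z^0,\\
P^0&=P_*+a^{-2}R-\langle Z\otimes Z\rangle+H,\\
P&=P^0-\bar{\mathcal A}\big[D_tZ+Z\cdot(\nabla U+\bar\nabla Z)+\bar\nabla\cdot P^0\big]^\circ,\\
\Phi^0&=a^{-3}\varphi-\big\langle\tfrac12(|Z|^2+\operatorname{tr}P)Z+PZ\big\rangle+\Psi,\\
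\Phi&=\Phi^0-\bar{\mathcal A}\big[\tfrac12(D_t+Z\cdot\bar\nabla)\operatorname{tr}P+P:(\nabla U+\bar\nabla Z)+\bar\nabla\cdot\Phi^0\big]^\circ.
\end{aligned}$$

Take $W=aZ$, $R'=a^2P$, $\varphi'=a^3\Phi$ and $\varsigma'=\varsigma$. These fields satisfy (12) exactly, with $R+a^2R_*$ in place of $R$. They leave the subsolution unchanged near the ends of the window.

By construction, $\nabla^*\cdot w$, $(\mathcal M')^\circ$ and $(\mathcal E')^\circ$ are negligible. Up to negligible terms,
$$\begin{aligned}
\mathcal M'&=D_tU+D_tW+w\cdot\nabla U+\nabla^*\cdot(W\otimes W+R'),\\
\mathcal E'+W\cdot\mathcal M'&=\tfrac12D_t(|W|^2+\operatorname{tr}R')+(W\otimes W+R'):\nabla U+W\cdot D_tU\\
&\qquad+\nabla^*\cdot\big(\tfrac12(|W|^2+\operatorname{tr}R')w+R'W+\varphi'\big).
\end{aligned}$$
Averaging and using (12), we see that the primed and unprimed reduced residuals differ negligibly. Thus Proposition 1 applies with $\epsilon=M^{-4}$, for any $\mathbf c=\mathcal O(1/n)$.

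*The Phases:* Let $Y^{(j)}$ be transported by $v+aZ$, with $Y^{(j)}=x_{j+2}$ at $t=j+\frac12$. The two phases in assertion 3 have their data at the ends of our window. Within the window, they therefore depend only on its own controls.

Call these phases $Y_2,Y_3$. Let $Y_b^0$ have the same data and be transported by $v$. Then $Y_b=Y_b^0+a\zeta_b$, where
$$(D_t+Z\cdot\bar\nabla)\zeta_b=-Z\cdot\nabla Y_b^0\tag{18}$$
and $\zeta_b$ vanishes at the appropriate end of the window. This is a transport equation in $(x,\eta)$, to which Lemma 1 applies. The gradient of $Y_b$ is represented by $k_b=\nabla Y_b^0+\bar\nabla\zeta_b$.

*Choice of Controls:* We want the quantity
$$\mathcal K(\mathbf c)=\big(e_1\cdot Pk_b,\quad k_c\cdot Pk_b-\chi^2\delta_{bc},\quad e_4\cdot Pk_b,\quad\Phi\cdot k_b\big)$$
to be very small where $\chi<\frac12$.

In the formulas above, discard the terms that are at least quadratic in $\mathbf c$, and those that carry a factor $1/n$. Using (17) and (18), what remains is
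$$Z=Z^0,\qquad P_{1b}=D_t^2\omega_b,\qquad\zeta_b=\partial_\eta\omega_b,\qquad k_b=e_b+\partial_\eta^2\omega_b\,e_1.$$
Hence $\mathcal K=\mathcal K_1+\mathcal K_2$, with linear part
$$\mathcal K_1\mathbf c=\big((D_t^2+\partial_\eta^2)\omega_b,\quad H_{bc},\quad H_{b4},\quad\Psi_b+\langle\chi^2D_t\partial_\eta\omega_b\rangle\big).$$

The remainder consists of the discarded terms. Thus $\mathcal K_2(0)=\mathcal O(1/n)$, and
$$\mathcal K_2(\mathbf c)-\mathcal K_2(\hat{\mathbf c})=\mathcal O(A/n)\qquad\text{if}\quad\mathbf c,\hat{\mathbf c}=\mathcal O(1/n),\quad\mathbf c-\hat{\mathbf c}=\mathcal O(A).\tag{19}$$
For the terms involving $\zeta_b$, this follows by subtracting the two equations (18). That first gives $\zeta_b-\hat\zeta_b=\mathcal O(A)$. It then gives the extra factor $1/n$ for the difference of $\zeta_b-\partial_\eta\omega_b$.

The operator $\mathcal K_1$ has a linear right inverse $\mathcal I$ on $\{\chi<\frac12\}$ that preserves $\mathcal O$-bounds. To construct it, take a cutoff $\iota(t)$ that equals one for $|t|\le\frac14$ and is supported in $|t|<\frac25$. Take also a Gevrey function $\varpi\ge0$ of $\chi$ that vanishes for $\chi\le\frac12$ and equals one for $\chi\ge\frac34$. Then
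$$F^\flat=\iota\,\big(F-\langle F\rangle\varpi/\langle\varpi\rangle\big)$$
has mean zero and equals $F$ where $\chi<\frac12$.

To find $\omega_b$, extend the datum $F^\flat$ periodically in time along each trajectory of $v$. Solve Poisson's equation in $(t,\eta)$ by Fourier series, and multiply the solution by $\iota$. The controls $H$ and $\Psi$ are then obtained by applying $\flat$ to the values they must take.

Now iterate $\mathbf c_0=0$, $\mathbf c_{l+1}=-\mathcal I\mathcal K_2(\mathbf c_l)$. By (19), we have $\mathbf c_l=\mathcal O(1/n)$ and $\mathbf c_{l+1}-\mathbf c_l=\mathcal O(n^{-l-1})$. Where $\chi<\frac12$,
$$\mathcal K(\mathbf c_{l+1})=\mathcal K_2(\mathbf c_{l+1})-\mathcal K_2(\mathbf c_l)=\mathcal O(n^{-l-2}).$$
After $16(m+1)$ steps this is $\mathcal O(M^{-4})$. For the resulting controls, $Z$, $P-P_*$ and $\Phi$ are $\mathcal O(1/n)$.

*Rescaling:* Apply Proposition 1 in every window, and pass to units $(\delta_+,\tau)$. Lengths and velocities are divided by $a$. By Proposition 1,
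$$a^{-1}D_tU=-a^{-1}\nabla\cdot R+\mathcal O(M^{-4}/a)=\mathcal O(1/n),$$
so Lemma 1 remains applicable. The phase $\eta$ now has gradient $\mathcal O(1)$. Hence two-scale $\mathcal O$-bounds become $\mathcal O$-bounds for the represented functions.

The new fields are $U/a+Z$, $P$, $\Phi$ and $a^{-3}\varsigma$, up to errors $\mathcal O(a^{-3}M^{-4})$. These errors are $\mathcal O(M^{-2})$ by (16). This gives assertion 1. Assertion 2 follows from the transport equation for $\nabla Y^{(j)}$. Assertion 3 follows from the bound on $\mathcal K$, since $e_1,k_2,k_3,e_4$ is within $\mathcal O(1/n)$ of the standard basis. ∎

*Proof of Proposition 2.* Start from Lemma 4, in units $(\delta_+,\tau)$, and drop the tildes.

In window $j$, use the phases $Y^{(j-2)},Y^{(j-1)},Y^{(j)}$ for $z<0$, and $Y^{(j+1)},Y^{(j-1)},Y^{(j)}$ for $z>0$. Order them so that $\Lambda=I+\mathcal O(1/n)$. These choices agree between consecutive windows. Only the phase $Y_i$ along the axis jumps at the wall. We interpolate the $i$th row of $\Lambda$ within $|z|\le z_0$.

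*The Profile:* Let $\chi\star\mathbf m$ denote the triple $\mathbf m$ with its matrix multiplied by $\chi^2$ and its other entries by $\chi^3$. Lemma 4 gives
$$(\Lambda R\Lambda^\top,\Lambda\varphi,\varsigma)=(P_*,0,0)+\mathbf d_\parallel+\chi\star\mathbf d_\perp+\mathcal O(M^{-2}).$$
Here $\mathbf d_\parallel$ is $i$-longitudinal, $\mathbf d_\perp$ is transverse, and both are $\mathcal O(1/n)$. Indeed, assertion 3 supplies $\mathbf d_\perp$ where $\chi<\frac12$. Division by powers of $\chi$ supplies it, with no error, where $\chi>\frac14$. Join the two choices by a cutoff in $\chi$.

Use Lemma 2 to give the blocks the following moments:

* block $0$: $\ \mathbf m_0+\mathbf d_\perp+(1-\iota)\mathbf d_\parallel$;
* block $l\ne0,i$: $\ (\frac12e_l\otimes e_l+e_4\otimes e_4,\,0,\,0)$;
* block $i$: $\ \big((1-\frac12\chi^2)e_i\otimes e_i+(6-5\chi^2)e_4\otimes e_4,\,0,\,0\big)+\iota\,\mathbf d_\parallel$.

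Set $W=W^{(i)}+\chi\sum_{l\ne i}W^{(l)}$. Near the ends of a window, $\chi=1$ and $\iota=0$, so the definition there does not depend on the axis. For $|z|\le3z_0$, the field $W$ is independent of $y_i$. Thus $W=\mathcal O(1)$ is a globally defined two-scale field.

Adding the moments of the blocks, we get, up to $\mathcal O(M^{-2})$,
$$\langle W\otimes W\rangle=R,\qquad\langle\tfrac12|W|^2w\rangle=\varphi,\qquad\langle\theta^3\rangle=\varsigma.\tag{20}$$

We shall use Proposition 1 with $N=M$ and $\epsilon=M^{-2}$, as (16) permits. In particular, $\nabla\cdot v$, $\mathcal M$ and $\mathcal E$ are $\mathcal O(M^{-2})$.

*The New Stress:* Define
$$w_1=-\nabla^\Lambda(\Delta^\Lambda)^{-1}\nabla\cdot w,\qquad F=(D_t+w\cdot\nabla)(U+W)+w_1\cdot\nabla^\Lambda W+w\cdot\nabla^\Lambda w_1.$$
The field $w_1$ is odd in $y$, and $F$ is even. Integrating by parts in $y$, and using (13) and (20), we find
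$$\begin{aligned}
\langle F\rangle&=D_tU+\nabla\cdot\langle W\otimes W\rangle=\mathcal O(M^{-2}),\\
\langle F\cdot W\rangle&=\tfrac12D_t\langle|W|^2\rangle+\langle W\otimes W\rangle:\nabla U+\nabla\cdot\langle\tfrac12|W|^2w\rangle=\mathcal O(M^{-2}).
\end{aligned}$$

Apply formula (11), with $\nabla^\Lambda$ and $(\Delta^\Lambda)^{-1}$ in place of $\nabla^*$ and $\mathcal G$. It gives an odd symmetric field $S^0$ with $\nabla^\Lambda\cdot S^0=-F^\circ$. Its average work is $\langle S^0:\nabla^\Lambda W\rangle=\langle F\cdot W\rangle$.

Now apply Lemma 3, with $\tilde\chi=0$ for $|z|\le2z_0$ and $\tilde\chi=1$ for $|z|\ge3z_0$. Near the common end of two windows, either axis may be used. There we join the two resulting tensors by a partition of unity in time. We obtain an odd, symmetric, trace-free two-scale field $S=\mathcal O(1)$ with
$$F+\nabla^\Lambda\cdot S=\mathcal O(M^{-2}),\qquad S:\nabla^\Lambda W=\mathcal O(M^{-2}).\tag{21}$$

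*The New Subsolution:* Take
$$U'=U+W+M^{-1}w_1,\qquad R'=M^{-1}S,\qquad\varphi'=0,\qquad\varsigma'=0.$$
By (13), the reduced residuals contain no terms of order $M$. Using $D_tY=\mathcal O(M^{-2})$ and $\operatorname{tr}S=0$, we get
$$\nabla^*\cdot v'=\mathcal O(M^{-1}),\qquad\mathcal M'=F+\nabla^\Lambda\cdot S+\mathcal O(M^{-1}),\qquad\mathcal E'=S:\nabla^\Lambda W+\mathcal O(M^{-1}).$$
All three are $\mathcal O(M^{-1})$, by (21).

In (12), every term of order $M^{-1}$ is odd in $y$ and so has mean zero. By (20), the relations (12) therefore hold up to $\mathcal O(M^{-2})$. Proposition 1 gives an exact subsolution with the two-scale bounds
$$U_+-U=\mathcal O(1),\qquad R_+=\mathcal O(M^{-1}),\qquad\varphi_+,\ \varsigma_+=\mathcal O(M^{-2}).$$

A derivative of a represented function costs a factor $CM$ in (10). Passing to units $(\delta_+,\tau_+)$ divides each derivative by $Mn_+^2$. Hence, for large $n_+$,
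$$\|\nabla U_+\|,\ \|D_t^+U_+\|\le Cn_+^{-2},\qquad\|R_+\|\le Cn_+^{-2m-2},\qquad\|\varphi_+\|,\ \|\varsigma_+\|\le Cn_+^{-4m-4}.$$
These bounds imply (15) at the new scale once $n_+\ge C$. The conditions on $\tau_+$ follow from its definition and (16). ∎

## 6. Proof of Theorem 1

It suffices to take $d=3$. A solution extends to higher dimensions as a function of three coordinates, with the extra velocity components equal to zero.

Choose $m\ge4$ with $\gamma<1/(3+5/m)$. For a large integer $n_0$, put $\delta_0=n_0^{-K}$ and $\tau_0=\delta_0^3$. Define $(\delta_k,\tau_k)$ by the rule of Section 5, and let $\pi_k=\sum_{l>k}\delta_l^2$. Then $\pi_k\in[\delta_{k+1}^2,2\delta_{k+1}^2]$.

*The Data:* Since $h_{pp}<0$, for small $\pi_0$ there is a Gevrey function $p(t)$, close to the pressure of the state $(\varrho_*,\bar s(t))$, such that
$$h_p(\bar s,p)+2\pi_0\,(h_{pss}/h_{ss})(\bar s,p)=1/\varrho_*.\tag{22}$$
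In (5) take
$$h(s,t)=h(s,p(t)),\qquad V(s,t)=h_p(s,p(t)),\qquad\Sigma=\varrho_*\dot{\bar s},\qquad\Pi=\dot p.$$
By Assumption 1, these data satisfy the hypotheses of Section 2, uniformly as $n_0\to\infty$.

Since $u=\varrho h-p$ and $\nabla p=0$, any weak solution of (5) solves (1), with entropy production $\Sigma$.

*The First Subsolution:* Fix a large constant $E_*$, and define $A(t)>0$ by
$$\tfrac12A^2=E_*-h(\bar s,p)+p/\varrho_*.$$
Let $\lambda=2\pi n_0^{-2}\tau_0^{-1}$ and $\mathbf n=(\sin\lambda x_3,-\cos\lambda x_3,0)$. Set
$$v=A(t)(\cos\lambda x_3,\sin\lambda x_3,0),\qquad R=-\frac{\dot A}{\lambda}(\mathbf n\otimes e_3+e_3\otimes\mathbf n),\qquad\vartheta=\varsigma=0,\quad\varphi=0.\tag{23}$$

With offset $\pi_0$, equations (6) and (22) give $\varrho=\varrho_*$. We also have
$$\nabla\cdot v=0,\qquad v\cdot\nabla v=0,\qquad\partial_tv+\nabla\cdot\mathsf R=0,\qquad\mathsf Rv=0.$$
Finally, $\varrho_*\frac d{dt}(\frac12A^2+h)=\Pi$. So all residuals in (7) vanish.

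In units $(\delta_0,\tau_0)$, the sizes of $\nabla U$, $D_tU$ and $R$ are at most $Cn_0^{-2}$, $C\delta_0^2$ and $Cn_0^2\delta_0$. Each further derivative in (10) costs a factor at most $C\delta_0$, because $v_3=0$. Thus (15) holds for large $n_0$.

*Convergence:* Apply Proposition 2 repeatedly, starting on a time interval slightly larger than $[0,t_*]$. The sums $\sum\delta_k$ and $\sum\tau_k$ tend to zero as $n_0\to\infty$. So all iterates are defined on $[0,t_*]$ and stay uniformly close to (23). In particular, they remain in a fixed compact set, as assumed in Section 2.

In the original units, (15) shows that the space-time Lipschitz constant of $U_k$ is at most $C/\tau_k$. By (16), $\tau_k\ge c\,\delta_k^{2+5/m}$ with $c>0$ independent of $k$. Interpolation gives
$$\|U_k-U_{k-1}\|_{C^\gamma}\le C\delta_k^{1-\gamma}\tau_k^{-\gamma}\le C'\delta_k^{\,1-\gamma(3+5/m)}.$$
The right side is summable, so $U_k$ converges in $C^\gamma$.

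The quantities $R_k,\varphi_k,\varsigma_k,\pi_k$ tend to zero uniformly. Passing to the limit in (6) and (7) gives a weak solution of (5). The fields $u$ and $\varrho$ are smooth functions of $(\vartheta,t)$, so they also belong to $C^\gamma$.

As $n_0\to\infty$, the total kinetic energy converges uniformly in time to $\varrho_*E_*-u(\varrho_*,\bar s(t))$. The derivative of this function is $-\varrho_*T\dot{\bar s}$. This proves the last assertion. ∎

## 7. Proof of Theorem 2

In (5) take
$$h=\tfrac12s^2,\qquad V=1,\qquad\bar s=0,\qquad\Sigma=0,\qquad\Pi=-\varepsilon.$$
Then $\Gamma\equiv0$ and $\varrho\equiv1$. Formula (23), with $\frac12A^2=E_*-\int_0^t\varepsilon$, is again a subsolution with offset $\pi_0$ at scale $(\delta_0,\tau_0)$. The argument of Section 6 gives a $C^\gamma$ solution $(v,s)$ of (5).

Regard $(v_1,v_2,v_3,s,0,\dots,0)$ as a velocity field on $\mathbb T^d$ that depends only on $x_1,x_2,x_3$ and $t$. For this field, (5) is exactly (4).

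Finally, let $\varrho=\varrho_*$ and $u=u_0+\varrho_*\int_0^t\varepsilon$. The pressure and the thermodynamic entropy depend only on time, and the velocity is divergence-free. Hence (4) implies (1). The first law of thermodynamics then gives $\Sigma=\dot u/T=\varrho_*\varepsilon/T$. ∎
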